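\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\rr}{\mathsf r}
\newcommand{\uu}{\mathsf u}
\newcommand{\dd}{\mathsf d}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}

\begin{document}

\title[Hydrodynamics without attractiveness or convexity]{Hydrodynamic limits beyond shocks for non-attractive long-range particle systems with arbitrary flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study mass conservative particle systems on $\Z^n$ with product invariant measures, made of a misanthrope dynamics with jump rates of order $|z|^{-(n+\alpha)}$ and an arbitrary finite-range dynamics. The rates are fixed and need not be attractive, and the flux need not be convex or have a fixed direction. For $1<\alpha\le\alpha_0(n)$, we prove that the density converges in Euler scale to Kru\v zkov's entropy solution for as long as its shocks stay below a fixed strength, and in particular for all times when the initial profile has small oscillation. When the drift is below a fixed threshold, the limit holds for all profiles and all times. The proof uses no coupling. It rests on a renormalization argument showing that an entropy inequality which holds approximately at one finite scale holds exactly in the limit.
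\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Euler scale behavior of asymmetric, mass conserving particle systems on $\Z^n$ after shocks have formed. The density is expected to solve a conservation law $\partial_t\rho+\operatorname{div}f(\rho)=0$. Such an equation has many weak solutions, and the problem is to show that the particles select the entropy solution of Kru\v zkov \cite{Kruz}.

For `attractive' systems, which preserve the order between configurations, Kru\v zkov's inequalities come from a coupling. This is the method of Rezakhanlou \cite{Rez}; see also Chapter 8 of \cite{KL}, and \cite{BGRS}, \cite{SSS} for a constructive approach in one dimension. Without attractiveness much less is known. Yau's method \cite{Yau} stops at the first singularity. The compensated compactness method of Fritz (cf.\ \cite{FT}, \cite{FN}) passes through shocks, but it is one dimensional and needs an artificial viscosity, a symmetric dynamics whose rate diverges with the scaling parameter. The general problem is described as open in the recent notes \cite{Snotes}.

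Systems with long jumps, of rate comparable to $|z|^{-(n+\alpha)}$, were studied by Jara \cite{Jara} in the symmetric case and by Sethuraman and Shahar \cite{SS} in the asymmetric case; see also \cite{GKX}. For $\alpha>1$, it is shown in \cite{SS} that long-range misanthrope processes converge to the entropy solution, provided they are attractive and the initial profile is constant at infinity.

Our purpose is to obtain Kru\v zkov's inequalities without any monotonicity of the rates. The difficulty is that a general system comes with only one convex entropy, the thermodynamic entropy $S$. One entropy selects the solution when $n=1$ and $f$ is strictly convex \cite{Panov}, \cite{DOW}. It does not when $f$ has inflection points \cite{LeF}, and when $n\ge2$ a flux which does not have a fixed direction typically has components with inflection points.

We consider the misanthrope processes of \cite{SS} with bounded occupation numbers and long jumps in all directions, to which any finite-range dynamics with the same invariant measures may be added. The exponent lies in an interval $1<\alpha\le\alpha_0(n)$ which depends only on the dimension. The results are as follows.

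For every such system there is an $\varepsilon_0>0$ such that the hydrodynamic limit is the entropy solution for as long as the local oscillation of this solution is at most $\varepsilon_0$ (Theorem \ref{weak}). There is no condition on the flux or on the size of the drift. If the drift is below a fixed threshold, the limit holds for all measurable profiles and all times (Theorem \ref{drift}). The first result comes from a stability property of the second law, valid from arbitrary initial states (Theorem \ref{stab}): one may delete the convexity of $S$ on a short interval, and add a small multiple of any Kru\v zkov entropy, and the resulting entropy is still dissipated.

The scheme of proof is an induction on scales. We call a space-time box of side $\ell$ `admissible' for a convex entropy if the entropy inequality holds there up to an error $\ell^{-\beta}$, together with a gain term due to the long jumps. At a given scale, admissibility survives small perturbations of the entropy and of the rates. If one simply adds the inequalities over a larger box, the errors accumulate. We show that they need not be added. For a level $c$, there are three kinds of boxes.
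\begin{itemize}
\item If the density lies substantially on both sides of $c$, the gain exceeds the error.
\item If it lies almost entirely on one side, Kru\v zkov's inequality at level $c$ reduces to conservation of mass. The small mass on the other side is destroyed quickly by the long jumps, and this pays for passing from one description to the other.
\item If it is close to $c$, the dynamics is nearly linear, and the error is superlinear in the distance to $c$.
\end{itemize}

Several ingredients have earlier sources. The local equilibrium estimates descend from \cite{GPV}, and the use of entropies of marginals in infinite volume from \cite{HS}. The relation between microscopic and macroscopic entropy, and the view of the second law as a large deviation bound, are due to Kosygina \cite{Kos} and to Jensen and Varadhan \cite{Var}. The formula for the entropy flux is as in \cite{TV}. Keeping long jumps as a source in Kru\v zkov's inequality follows Alibaud \cite{Ali}, and the interaction of positive and negative parts through a nonlocal kernel is used in the spirit of Caffarelli and Vasseur \cite{CV}. The counting of bad boxes is the usual one in multiscale analysis. To our knowledge, the renormalization of entropy inequalities is new.

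Section \ref{models} defines the processes, and Section \ref{results} states the results. After preliminaries in Section \ref{prelim}, we derive the theorems in Section \ref{outline} from four propositions, which are proved in Sections \ref{micro}--\ref{base}.

\section{Models}\label{models}

Fix $n,K\ge1$. A configuration is an element $\eta=(\eta_x)$ of $\{0,\dots,K\}^{\Z^n}$. We write $\eta^{x,y}$ for the result of moving a particle from $x$ to $y$, and $\tau_x$ for the shift, $(\tau_x\eta)_y=\eta_{x+y}$. The generator is $\mathcal L=\mathcal L_p+\mathcal L_0$, where
\begin{align*}
\mathcal L_pF(\eta)&=\sum_{x,z}p(z)\,g(\eta_x)h(\eta_{x+z})\big(F(\eta^{x,x+z})-F(\eta)\big),\\
\mathcal L_0F(\eta)&=\sum_{x,z}\rr_z(\tau_x\eta)\big(F(\eta^{x,x+z})-F(\eta)\big).
\end{align*}

\subsection{Long-range transitions}
We assume that $p(0)=0$ and, for some $\alpha>1$ and $C_0<\infty$,
\[
C_0^{-1}|z|^{-n-\alpha}\le p(z)\le C_0|z|^{-n-\alpha},\qquad z\ne0 .
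\]
No symmetry is required. We take
\[
g(0)=0,\qquad g(K)=1,\qquad 0<g(k)<1\ \text{ for }0<k<K,\qquad h=1-g .
\]
Up to normalization, these are the decomposable misanthrope rates of \cite{Coc}, \cite{SS} with at most $K$ particles per site. The function $g$ need not be monotone. We abbreviate $g_x=g(\eta_x)$ and $h_x=h(\eta_x)$.

\subsection{Invariant measures}
For $\Phi\in[0,1]$ and $\Psi=1-\Phi$, the relations
\begin{equation}\label{rec}
g(k+1)\,\Psi\,\nu(k+1)=h(k)\,\Phi\,\nu(k),\qquad 0\le k<K,
\end{equation}
determine a probability on $\{0,\dots,K\}$, under which $g$ has mean $\Phi$. Its mean $\rho$ is a smooth function of $\Phi$ with positive derivative on $[0,1]$. We therefore write $\Phi=\Phi(\rho)$, $\Psi=\Psi(\rho)$, and use $\nu_\rho$ both for this probability and for the product measure, which is invariant for $\mathcal L_p$.

From now on $\nu$ is the measure with $\Phi=1/2$. The thermodynamic entropy $S(\rho)$ is the one-site relative entropy of $\nu_\rho$ with respect to $\nu$. It satisfies
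\[
\theta:=S'=\log(\Phi/\Psi),\qquad S''(\rho)\asymp1/\min(\rho,K-\rho).
\]

\subsection{Finite-range transitions and the flux}
The rates $\rr_z$ take values in $[0,C_0]$ and depend only on the sites $|y|\le C_0$. They vanish if $|z|>C_0$, $\eta_0=0$ or $\eta_z=K$. We assume only that the measures $\nu_\rho$ are invariant for $\mathcal L_0$. The choice $\mathcal L_0=0$ is allowed. The flux is
\[
f=f_0+\Big(\sum_zz\,p(z)\Big)\Phi\Psi,\qquad f_0(\rho)=\sum_zz\,E_{\nu_\rho}[\rr_z].
\]

\subsection{Initial and empirical measures}
Let $\rho_0:\R^n\to[0,K]$ be measurable. At level $N$ we start from the product measure whose marginal at $x$ is $\nu_{\rho^N(x)}$, where $\rho^N(x)$ is the average of $\rho_0$ on the cube of side $1/N$ centered at $x/N$. Let $\rho\in C([0,\infty);L^1_{loc})$ be the entropy solution of
\[
\partial_t\rho+\operatorname{div}f(\rho)=0,\qquad\rho(0,\cdot)=\rho_0 .
\]
We say that \emph{the hydrodynamic limit holds at time $t$} if, for all $G\in C_c(\R^n)$,
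\[
\lim_{N\to\infty}\E\Big|N^{-n}\sum_xG(x/N)\,\eta_x(Nt)-\int G(x)\rho(t,x)\,dx\Big|=0 .
\]

\section{Results}\label{results}

There is a number $\alpha_0(n)>1$, depending only on the dimension, such that the following three theorems hold for every process of Section \ref{models} with $1<\alpha\le\alpha_0(n)$.

\begin{thm}\label{weak}
There is an $\varepsilon_0>0$, depending only on the process, with the following property. Suppose that, for some $r_0>0$ and all $t\le T$, the essential oscillation of $\rho(t,\cdot)$ on every ball of radius $r_0$ is at most $\varepsilon_0$. Then the hydrodynamic limit holds at all times $t\le T$.

In particular, if $\rho_0$ takes values in an interval of length $\varepsilon_0$, the hydrodynamic limit holds at all times.
\end{thm}

\begin{thm}\label{drift}
There is an $\varepsilon_1=\varepsilon_1(n,\alpha,K,g,C_0)>0$ such that, if
\[
\sum_z|z|\,|p(z)-p(-z)|+\sup|f_0|\le\varepsilon_1,
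\]
then the hydrodynamic limit holds for every $\rho_0$ and at all times.
\end{thm}

For the third result, the initial laws are arbitrary. Let $\tilde u^N(t,x)$ be a smooth average of $\eta$ over a space-time window of size $N^{1-\gamma}$ around $(Nt,Nx)$, where $\gamma=\gamma(n)>0$ is fixed in Section \ref{prelim}. Along subsequences, the laws of $\tilde u^N(t,x)$ converge, weakly in $(t,x)$, to a family $\mathsf Y_{t,x}$ of probabilities on $[0,K]$. A convex Lipschitz function $E$ is \emph{dissipated} if every such limit satisfies
\[
\partial_t\langle\mathsf Y,E\rangle+\operatorname{div}\langle\mathsf Y,q_E\rangle\le0\quad\text{on }(0,\infty)\times\R^n,\qquad q_E'=E'f' .
\]

\begin{thm}\label{stab}
There is an $\varepsilon_0>0$ with the following property. For each interval $I\subset[0,K]$ of length at most $\varepsilon_0$ there is a convex Lipschitz $E_I\ge0$, whose zero set contains $I$ and has length at most $3\varepsilon_0$, such that $E_I$ and all the functions $E_I+\varepsilon_0(\cdot-c)_+$, $c\in[0,K]$, are dissipated.
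\end{thm}

\subsection{Remarks}

{\bf 1.} {\it Scope.} Neither $\varepsilon_0$ nor $\varepsilon_1$ depends on $N$, and no part of the generator is accelerated. The profile $\rho_0$ in Theorem \ref{weak} may have large amplitude. For instance, if $\rho$ is uniformly continuous up to the time its gradient blows up, the local maximum principle shows that the hypothesis holds on a strictly longer time interval.

{\bf 2.} {\it Fluxes.} Let $K=1$, and let a particle jump from $x$ to an empty site $x\pm ke_i$ when all sites in between are occupied. This preserves the Bernoulli measures and has flux $\pm k\rho^k(1-\rho)e_i$. Hence, for any $p$, every polynomial $f:[0,1]\to\R^n$ with $f(0)=f(1)=0$ is the flux of a process covered by Theorem \ref{weak}.

{\bf 3.} {\it Strong shocks.} Some restriction of the kind in Theorems \ref{weak} and \ref{drift} is to be expected. For non-convex flux, regularizations which dissipate one entropy can produce strong shocks that violate Kru\v zkov's condition \cite{JMS}, \cite{LeF}. We prove no such statement for particle systems.

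{\bf 4.} {\it Limitations.} The number $\alpha_0(n)$ given by the proof is close to $1$. We use the lower bound on $p$ in all directions and the bound on the occupation numbers. Thus the two-sided kernels of \cite[Section 3.1]{SS} are covered, but the totally asymmetric kernel and zero-range processes are not.

\section{Preliminaries}\label{prelim}

\subsection{Scales}
Put $\gamma_0=1/(100n)$. For a large real number $\ell$, let
\[
\delta_0=\ell^{-\gamma_0},\quad\delta_1=\delta_0^{1/40},\quad\delta_2=\delta_0^{1/80},\quad\delta_3=\delta_2^{1/16},\quad\delta=\delta_3^{1/10}=:\ell^{-\gamma}.
\]
We use three more exponents $\gamma\gg\kappa\gg\beta\gg b>0$, each small in terms of $n$ and the preceding one, and we set $\alpha_0=1+b$. Let
\[
R=\ell^\kappa,\quad\mu=R^{-2},\quad\Gamma=\ell^b,\quad\sigma=\Gamma^{-3},\quad\lambda=\ell^{1-\alpha}\in[\Gamma^{-1},1],\quad J=\lceil10\kappa/b\rceil .
\]
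Thus $\Gamma^{-J}\le\mu^5$.

A letter $C$ \emph{in an exponent} denotes a number which depends on $n$ but not on the choice of $\kappa,\beta,b$. Other constants, including those in $\lesssim$ and in the phrase `$\ell$ large', may depend on $n,\alpha,K,g,C_0$ and the exponents. A quantity is \emph{negligible} if it is $O(\delta^{1/C})$. By the choice of $\kappa$, it is then smaller than each power of $\mu$ that occurs.

\subsection{Boxes}
Extend $\eta$ to $\R^{1+n}$, constant on unit cells and constant for negative times. Let $u_\ell$ be its convolution with a smooth, even, compactly supported product mollifier at scale $r=\delta_0\ell$.

An \emph{$\ell$-box} is specified by a center $\ell i$, where $i\in\Z^{1+n}$ has time coordinate at least $6$. In a given box we use the rescaled field $u(t,x)=u_\ell(\ell i+\ell(t,x))$ and the kernel $k(z)=\ell^{n+1}p([\ell z])$, where $[\cdot]$ is the nearest lattice point. Then
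\[
\int|z|k(z)\,dz\lesssim1,\qquad k(z)\lesssim\lambda|z|^{-n-\alpha}.
\]
The matching lower bound on $k$ holds for $|z|\ge\sqrt n/\ell$, and smaller $z$ contribute negligibly wherever we use it. With $\langle x\rangle=(1+|x|^2)^{1/2}$, put
\[
Q_a=(-a,a)^{1+n},\qquad\|F\|=\int_{-3}^3\int\langle x\rangle^{-n-\alpha}|F(t,x)|\,dx\,dt .
\]
Let $\mathcal T_a$ be the set of $1$-Lipschitz functions $\varphi\ge0$ which vanish outside $Q_a$. A bar denotes mollification in time at scale $\delta^{1/4}$. We write $\varphi^\square$ for the moving average of $\varphi$ over spatial cubes of side $\delta_3$.

\subsection{Entropy production}
For a level $c\in[0,K]$, let
\[
v=u-c,\qquad V_\pm=(\Phi(u)-\Phi(c))_\pm\asymp v_\pm,\qquad q_\pm=\pm\one_{\pm v>0}\,(f_0(u)-f_0(c)).
\]
Write $k_s(z)=\min(k(z),k(-z))$ and $k_a=k-k_s$, and set
\[
T(x,y)=k_s(y-x)+k_a(y-x)\Psi(u(y))+k_a(x-y)\Phi(c)\asymp k(y-x).
\]
Here and below, $x$ and $y$ are taken at the same time $t$. The productions of the two Kru\v zkov entropies $v_\pm$ are
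\begin{equation}\label{prod}
\Pi_c^\pm(\varphi)=-\int(v_\pm\partial_t\varphi+q_\pm\cdot\nabla\varphi)-\iiint T(x,y)V_\pm(x)\big(\varphi(y)-\varphi(x)\big).
\end{equation}
Using $\Psi=1-\Phi$ and exchanging $x$ and $y$, one finds that their difference does not depend on $c$:
\[
\Pi(\varphi):=\Pi^+_c(\varphi)-\Pi_c^-(\varphi)=-\int(u\partial_t\varphi+f_0(u)\cdot\nabla\varphi)-\iiint k(y-x)\Phi(u(x))\Psi(u(y))\big(\varphi(y)-\varphi(x)\big).
\]

Given an even function $m:\R^n\to[0,1]$, define the inflows and outflows
\[
I_\pm(x)=\int m(x-y)T(y,x)V_\pm(y)\,dy,\qquad O_\pm(x)=V_\pm(x)\int m(x-y)T(x,y)\,dy .
\]
The part of the triple integral in \eqref{prod} weighted by $m$ is $\int\varphi(I_\pm-O_\pm)$. The net inflow $\mathcal N_m=I_+-I_--O_++O_-$ does not depend on $c$. For every $\chi\in[0,1]$,
\begin{equation}\label{kato}
\chi\,\mathcal N_m=(I_+-O_+)-\big[(1-\chi)I_++\chi I_-\big]+\big[(1-\chi)O_++\chi O_-\big].
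\end{equation}
When $\chi=\one_{u>c}$ the last bracket vanishes, and we call the first bracket $\mathcal D_c^m$.

The first bracket is always at least $\min(I_+,I_-)$. This suggests the \emph{gain}
\[
G_c=\min(k_\sigma*v_+,\,k_\sigma*v_-),\qquad k_\sigma(z)=c_0\lambda(\sigma^2+|z|^2)^{-(n+\alpha)/2}.
\]
The convolution is in space, and $c_0>0$ is fixed so that $T(x,y)V_\pm(x)\ge c_0\lambda|x-y|^{-n-\alpha}v_\pm(x)$ for $|x-y|\ge\sqrt n/\ell$.

For $\varphi\in\mathcal T_3$ we have $\int k(y-x)|\varphi(y)-\varphi(x)|\,dy\lesssim\langle x\rangle^{-n-\alpha}$. It follows that
\begin{equation}\label{triv}
|\Pi_c^\pm(\varphi)|+\int\varphi G_c\lesssim\Gamma^C\|v_\pm\|,
\end{equation}
and that
\begin{equation}\label{lip}
\text{replacing $(u,c)$ by $(u',c')$ changes $\Pi^\pm_c(\varphi)$ and $\textstyle\int\varphi G_c$ by }O\big(\Gamma^C(\|u-u'\|+|c-c'|)\big).
\end{equation}

\subsection{Regular and admissible boxes}
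A box is \emph{regular} if the following three conditions hold.
\begin{itemize}
\item[(R1)] $\|u(\cdot+w)-u\|\le\Gamma|w|^{1/8}+\delta$ for all $w\in\R^{1+n}$ with $|w|\le1$.
\item[(R2)] $|\Pi(\varphi)|\le\delta$ for all Lipschitz $\varphi$ which vanish for $|t|\ge3$ and satisfy $|\varphi|+|\nabla_{t,x}\varphi|\le\langle x\rangle^{-n-\alpha}$.
\item[(R3)] With $m=\one_{|z|>\delta_2}$, for all $\varphi\in\mathcal T_3$,
\[
\int_{\delta_1}^{K-\delta_1}\Big[\Pi_c^+(\varphi^\square)+\int\varphi^\square\mathcal D_c^m\Big]S''(c)\,dc\le\delta .
\]
\end{itemize}
Condition (R2) is conservation of mass and (R3) is the second law. Because of the factor $\Gamma$, condition (R1) gives no compactness at the scale of the box.

We identify a convex entropy with its second derivative $\m$, a finite measure on $[0,K]$. A box is \emph{admissible} for $\m$ if
\begin{equation}\label{adm}
\int\Big[\Pi_c^+(\varphi)+\vartheta_\ell\int\varphi G_c\Big]\m(dc)\le\ell^{-\beta}\quad\text{for all }\varphi\in\mathcal T_1,\qquad\vartheta_\ell=\frac12+\frac1{\log\ell}.
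\end{equation}
We call $\m\neq0$ \emph{$\Gamma$-thick} if $\m([0,K])\le\Gamma$, and $\m([c-s,c+s])\ge s/\Gamma$ for all $c\in\operatorname{supp}\m$ and $0<s\le K$.

\section{Proof outline: Hydrodynamic limits}\label{outline}

The only probabilistic estimate on boxes is the first proposition.

\begin{prop}\label{Preg}
For $\ell$ large, any initial configuration, and any finite set $F$ of $\ell$-boxes,
\[
\PP(\text{no box of $F$ is regular})\le\exp(-|F|\ell^{1/4}).
\]
\end{prop}

The other three are deterministic.

\begin{prop}\label{Pflat}
Let $\varpi=1/(8n+12)$. For $\ell$ large, in a regular box, for all $c\in[0,K]$ and $\varphi\in\mathcal T_1$,
\[
\Pi_c^+(\varphi)+\int\varphi G_c\le\Gamma^C\big(\|u-c\|+\mu\big)^{1+\varpi}.
\]
\end{prop}

\begin{prop}\label{Pren}
Let $\ell$ be large, let $\m$ be $\Gamma$-thick, and let $L=R\ell$. Consider a regular $L$-box, and measure positions from its center in units of $\ell$. Suppose that all $\ell$-boxes centered in $\{|t|\le4R,\ |x|\le R^5\}$ are regular, and that fewer than $R^{1/2}$ of those centered in $Q_{2R}$ are inadmissible. Then the $L$-box is admissible.
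\end{prop}

Given $\ell_0$, put $\varepsilon_0=K/\lceil\ell_0^{4\beta}\rceil$ and divide $[0,K]$ into cells of length $\varepsilon_0$. For an interval $I$ of length at most $\varepsilon_0$, remove the two end cells and two adjacent cells covering $I$. Let $\m_I$ be the restriction of $S''(c)\,dc$ to what remains.

\begin{prop}\label{Pbase}
Let $\ell_0$ be large and $\ell_0\le\ell\le\ell_0^{1+\kappa}$. A regular $\ell$-box is admissible for each of the following measures, all of which are $\ell_0^b$-thick:
\begin{itemize}
\item[(a)] $\m_I$, and $\m_I$ plus an atom of mass $\varepsilon_0$ at any point;
\item[(b)] a unit atom at any point, if the hypothesis of Theorem \ref{drift} holds with $\varepsilon_1=1/\ell_0$.
\end{itemize}
\end{prop}

We now prove the theorems. Fix $\ell_0$ large, and let $\m$ be as in Proposition \ref{Pbase}.

\step1 We claim that, for all $\ell\ge\ell_0$ and all finite sets $F$ of $\ell$-boxes,
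\begin{equation}\label{allscales}
\PP(\text{no box of $F$ is admissible})\le\exp(-|F|\ell^{1/8}).
\end{equation}
For $\ell\le\ell_0^{1+\kappa}$ this follows from Propositions \ref{Preg} and \ref{Pbase}. It suffices to pass from $\ell$ to $L=\ell^{1+\kappa}$.

If all $L$-boxes of $F$ are inadmissible, one of the three hypotheses of Proposition \ref{Pren} fails for a third of them. So either $|F|/3$ of them are irregular, or there are $|F|R^{-C}$ irregular $\ell$-boxes, or there are $c|F|R^{1/2}$ inadmissible $\ell$-boxes. These $\ell$-boxes lie in a given set of size $|F|R^C$, and the number of ways to choose them is at most $R^C$ per chosen box. The total probability is therefore at most
\[
e^{-c|F|L^{1/4}}+e^{-c|F|R^{-C}\ell^{1/4}}+e^{-c|F|R^{1/2}\ell^{1/8}}\le e^{-|F|L^{1/8}} .
\]

\step2 Next, $E=\int(\cdot-c)_+\,\m(dc)$ is dissipated. Take a smooth test function $\varphi\ge0$ with compact support in $t>0$. Let $\ell$ be a small fixed multiple of $N$, and use a partition of unity to reduce to finitely many $\ell$-boxes. With probability tending to one, they are all regular and admissible.

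Drop the gain in \eqref{adm}. In \eqref{prod}, jumps longer than $\delta$ contribute $O((\delta\ell)^{1-\alpha})=o(1)$. For shorter jumps, (R1) allows us to replace $u(y)$ by $u(x)$, and
\begin{equation}\label{localflux}
\big(\Psi(u)-\Phi(c)\big)V_+=\one_{u>c}\big(\Phi\Psi(u)-\Phi\Psi(c)\big).
\end{equation}
By (R1) again, we may replace $u_\ell$ by $\tilde u^N$. Taking expectations gives the claim. In the same way, (R2) gives $\partial_t\langle\mathsf Y,\mathrm{id}\rangle+\operatorname{div}\langle\mathsf Y,f\rangle=0$, so affine functions may be added to $E$. Theorem \ref{stab} follows, with $E_I''=\m_I$ and $E_I=0$ on the cells covering $I$.

\step3 Now start from the product measures of Section \ref{models}. The martingale for the empirical density has vanishing variance, and $\sum|z|p(z)<\infty$. So, for smooth $G$, the quantity $N^{-n}\sum G(x/N)\eta_x(Nt)$ changes in $L^1(\PP)$ by at most $C_G|t-s|+o(1)$ between times $s$ and $t$. In particular $\langle\mathsf Y_{t,\cdot},\mathrm{id}\rangle\to\rho_0$ weakly as $t\downarrow0$.

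Let $B$ be a cube. By \eqref{dir} below, with $\QQ=\PP$, the relative entropy of the marginal on $NB$ at time $Nt$ is at most $N^n(\int_BS(\rho_0)+C_Bt+o(1))$. Under $\nu$, a block of $j$ sites has density $a$ with probability at most $e^{-jS(a)}$. The entropy inequality and Jensen's inequality then give
\[
\int_B\langle\mathsf Y_{t,x},S\rangle\,dx\le\int_BS(\rho_0)\,dx+C_Bt\quad\text{for a.e. }t .
\]
Since $S$ is uniformly convex, $\int_B\langle\mathsf Y_{t,x},|\cdot-\rho_0(x)|\rangle\,dx\to0$ as $t\downarrow0$ outside a null set.

\step4 We use the following result of DiPerna \cite[Section 4]{DiP}. On an open set where $\mathsf Y$ satisfies all of Kru\v zkov's inequalities,
\begin{equation}\label{dip}
\partial_t\langle\mathsf Y,|\cdot-\rho|\rangle+\operatorname{div}\langle\mathsf Y,\operatorname{sgn}(\cdot-\rho)(f-f(\rho))\rangle\le0 .
\end{equation}
In the setting of Theorem \ref{drift}, this holds for all $t>0$. Integrating over cones and using Step 3 shows that $\mathsf Y_{t,x}$ is the point mass at $\rho(t,x)$.

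In the setting of Theorem \ref{weak}, suppose this identification is known for $t<t_0$, where $0\le t_0\le T$. By Step 3, or by continuity of $\rho$ if $t_0>0$, the entropy inequalities for $\mathsf Y$ hold from time $t_0$ with datum $\rho(t_0,\cdot)$. On a ball of radius $r_0$ this datum takes values in an interval $I$ of length $\varepsilon_0$. Let $V=1+\sup|f'|$, and consider the cone over this ball which shrinks at speed $V$.

We may take $|q_{E_I}|\le VE_I$. Hence $\langle\mathsf Y,E_I\rangle=0$ in the cone. There, the inequality for $E_I+\varepsilon_0(\cdot-c)_+$ is Kru\v zkov's inequality at level $c$, and \eqref{dip} identifies $\mathsf Y$. As the ball is arbitrary, we have advanced $t_0$ by $r_0/(2V)$, and finitely many repetitions reach $T$.

In both cases $\tilde u^N\to\rho$ in $L^1_{loc}$, in mean. The equicontinuity in Step 3 gives convergence at each fixed time. The last assertion of Theorem \ref{weak} follows from the maximum principle for $\rho$. \qed

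\section{Local equilibrium and the second law: Proof of Proposition \ref{Preg}}\label{micro}

In this section we use microscopic coordinates, measured from the center of a box.

\step1 We first reduce to a deterministic profile. To each box attach the region $\{|t|\le5\ell,\ |x|\le3\ell^{1+\gamma_0}\}$. Choose $F'\subset F$ with disjoint regions and $|F'|\gtrsim|F|\ell^{-n\gamma_0}$. It is enough to rule out that all boxes of $F'$ are irregular with probability at least $\exp(-|F'|\ell^{1/2})$.

The field $u_\ell$ is Lipschitz with constant $O(1/r)$. So this event splits into at most $\exp(|F'|\ell^{1/2})$ pieces, on each of which $u_\ell$ is determined to within $\delta_0$ in all the regions. Let $\QQ$ be $\PP$ conditioned on the most likely piece, and let $\uu$ be one realization of $u_\ell$ from that piece. The relative entropy of $\QQ$ with respect to $\PP$ is at most $2|F'|\ell^{1/2}$.

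By Girsanov's theorem for point processes \cite[Chapter III]{JS}, a jump with rate $\rr$ under $\PP$ has intensity $\xi\rr$ under $\QQ$, for a predictable $\xi\geq 0$. The relative entropy dominates
\[
\sum_{\text{jumps}}E_\QQ\int\rr\,\Ent(\xi)\,dt,\qquad\Ent(\xi)=\xi\log\xi-\xi+1 .
\]
A jump has endpoints in at most two regions. Hence there is a box for which the jumps meeting its region contribute at most $4\ell^{1/2}$ to this sum. We call this contribution the \emph{cost}. We will show that $\uu$ satisfies (R1)--(R3) in this box, which is a contradiction.

From now on $E=E_\QQ$. `On average' means averaged over $|t|\le4\ell$ and over any spatial cube of side $\ell$ within $|x|\le2\ell^{1+\gamma_0}$. We use repeatedly that
\begin{equation}\label{young}
\xi y\le\Ent(\xi)+e^y-1,\qquad|\xi-1|\le\epsilon+C\epsilon^{-1}\Ent(\xi)\quad(0<\epsilon\le1).
\end{equation}

\step2 We record an algebraic fact. Let $\mathsf w$ be the local function such that $E_\nu[\sum_z\rr_z(G(\eta^{0,z})-G(\eta))]=E_\nu[\mathsf wG]$ for all local $G$. Invariance gives $\sum_xE_\nu[G\,\tau_x\mathsf w]=0$. So, in a product orthonormal basis, the coefficients of $\mathsf w$ add to zero over each translation class. Therefore
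\[
\mathsf w=\sum_i(\tau_{e_i}\psi_i-\psi_i)
\]
for some local functions $\psi_i$. Take for $G$ the density of the product measure with chemical potential $\theta+a\cdot x$ on a large cube, and differentiate at $a=0$. With $\tilde\psi(\rho)=E_{\nu_\rho}[\psi]$, this gives the first of the identities
\begin{equation}\label{onsager}
d\tilde\psi/d\theta=f_0,\qquad d\Phi/d\theta=\Phi\Psi .
\end{equation}
For a jump of $\mathcal L_p$ from $x$ to $y$, the analogue of $\mathsf w$ is $p(y-x)(g_yh_x-g_xh_y)=p(y-x)(g_y-g_x)$.

\step3 Next we bound the Dirichlet form. For a cube $\Lambda$, let $f_\Lambda$ be the density of the time $t$ marginal of $\QQ$ on $\Lambda$ with respect to $\nu$, and let $H_\Lambda=E_\nu[f_\Lambda\log f_\Lambda]$. For a jump $\eta\to\eta'$, put $X=f_\Lambda(\eta')/f_\Lambda(\eta)$. Then
\begin{equation}\label{Hdot}
\dot H_\Lambda\le\sum_{\text{jumps}}E[\rr\,\xi\log X].
\end{equation}
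(If $f_\Lambda$ has zeros, add a constant to it and let the constant decrease to zero.)

For jumps of $\mathcal L_p$ inside $\Lambda$, use $\xi\log X\le2\Ent(\xi)+(X-1)-(\sqrt X-1)^2$. For the others, use $\xi\log X\le\Ent(\xi)+X-1$. By Step 2, the terms $E[\rr(X-1)]$ of interior jumps telescope. For the remaining jumps, $E[\rr X]$ is at most a constant times the maximal rate. Since $\sum|z|p(z)<\infty$, we get
\begin{equation}\label{dir}
\dot H_\Lambda+\sum_{x\in\Lambda}D_x\le C|\Lambda|^{(n-1)/n}+2\sum_{\text{jumps meeting }\Lambda}E[\rr\,\Ent(\xi)].
\end{equation}
Here $D_x=\sum_{y\in\Lambda}p(y-x)D_{xy}$ and $D_{xy}=E_\nu\big[g_xh_y\big(\sqrt{f_\Lambda(\eta^{x,y})}-\sqrt{f_\Lambda(\eta)}\big)^2\big]$.

To study a cube of side $\ell$, take $\Lambda$ concentric, with side a large multiple of $\ell$. As $H_\Lambda\lesssim\ell^n$, we find that $D_x\lesssim1/\ell$ on average, and also over $|t|\le5\ell$. By the Cauchy--Schwarz inequality, for functions $|F|\le1$ of $\eta_\Lambda$,
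\begin{equation}\label{swap}
\big|E[g_xh_yF(\eta)]-E[g_yh_xF(\eta^{y,x})]\big|\le2\sqrt{D_{xy}} .
\end{equation}

\step4 We now establish local equilibrium. Let $r\le s\le\ell$. Let $a$ and $a'$ be probability weights of size $O(r^{-n})$ and $O(s^{-n})$, supported within distance $O(r)$ and $O(s)$ of a given point. Put $\pi(k)=\sum a(x)\one_{\eta_x=k}$, $\hat g=\sum a'(y)g_y$, and
\[
\Delta_k=g(k+1)(1-\hat g)\pi(k+1)-h(k)\hat g\,\pi(k).
\]
Apply \eqref{swap} with $F=\one_{\eta_x=k+1}\Delta_k$, and sum against $a(x)a'(y)$. One jump changes $\Delta_k$ by $O(r^{-n})$, so
\[
E[\Delta_k^2]\lesssim\Big(s^\alpha\sum a(x)D_x\Big)^{1/2}+r^{-n}.
\]
The recursion \eqref{rec} is stable: solve it upwards if $\hat g\le1/2$, and downwards otherwise. Thus $\pi$ is within $C\max|\Delta_k|$ of $\nu_{\Phi^{-1}(\hat g)}$.

Take for $a$ the spatial mollifier, and let $u^a(t,x)$ be the resulting density, so that $u_\ell$ is a time mollification of $u^a$. We have shown that
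\begin{equation}\label{twoblock}
E|\Phi(u^a)-\hat g|\lesssim\Big(s^\alpha\sum a(x)D_x\Big)^{1/4}+r^{-n/2}.
\end{equation}

Using one $a'$ for two points, we see that $u^a$ is within $C(\Gamma s/\ell)^{1/4}$ of its spatial mollification at scale $s$, in mean and on average. Under a space-time shift $w$, this mollification changes in mean by at most $C(|w|/s+s^{-n}\ell^{1/2})$; for time shifts, count the jumps and use \eqref{young}. Choose $s^2=\ell\max(|w|,r)$. We obtain $E|u^a-\uu|\lesssim\Gamma^{1/4}\delta_0^{1/8}$ on average, and then, for $|w|\le\ell$ and on average over $|t|\le3\ell$,
\begin{equation}\label{modulus}
|\uu(\cdot+w)-\uu|\lesssim\Gamma^{1/4}\big((|w|/\ell)^{1/8}+\delta_0^{1/8}\big).
\end{equation}
This proves (R1), since $|x|>\ell^{1+\gamma_0}$ contributes $O(\delta_0)$ to the norm.

Now let $A\not\ni x$ be a set of sites within distance $\ell$ of $x$, which omits at least $cr^n$ sites within distance $3r$ of $x$. Let $a'$ be uniform on the omitted sites other than $x$. Apply \eqref{swap} to $\one_{\eta_x=k+1}F(\eta_A)$, average over $y$, and replace $\hat g$ by $\Phi(\uu(t,x))$ using \eqref{twoblock}. The conditional law of $\eta_x$ given $\eta_A$ then satisfies \eqref{rec} approximately, and so
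\begin{equation}\label{LE}
E\big|\mathrm{Law}(\eta_x\mid\eta_A)-\nu_{\uu(t,x)}\big|\le\epsilon(t,x),\qquad\epsilon\lesssim\delta_0^{1/10}\text{ on average}.
\end{equation}
The function $\epsilon\ge r^{-n}$ does not depend on $A$. We need three consequences.
\begin{itemize}
\item[(i)] The expectation of a local function at $x$ is close to its $\nu_{\uu(t,x)}$-mean, with error bounded by $C\sum\epsilon$ over its support.
\item[(ii)] For weights $|a(y)|\le r^{-n}$ on a cube of side $r$, the quantity $E|\sum a(y)(g_y-\Phi(\uu(t,y)))|$ is at most $C$ times the square root of the mean of $\epsilon$ on the cube. To see this, expand the second moment.
\item[(iii)] For a cube of side $\delta_3\ell$, $H_\Lambda=\sum_{x\in\Lambda}\big(S(\uu(t,x))+O(\sqrt{\epsilon(t,x)})\big)$. This is the chain rule for entropy in lexicographic order.
\end{itemize}

\step5 For a test function at scale $\ell$, supported in a cube of side $O(\ell)$,
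\[
-\int\sum_x\partial_t\varphi\,E[\eta_x]\,dt=\sum_{\text{jumps }x\to y}\int E[\rr\xi]\,\big(\varphi(y)-\varphi(x)\big)\,dt .
\]
Replace $\xi$ by $1$ using \eqref{young}. Evaluate the rates by \eqref{LE} for jumps of length at most $r$, and by (i) and (ii) for longer ones. After division by $\ell^n$, jumps longer than $\ell^{1+\gamma_0}/2$ contribute $O(\delta_0)$. Here and below, sums become integrals after averaging over translates of $\varphi$ by a unit cell, because $\uu$ varies by $O(1/r)$ on a cell.

We obtain $|\Pi(\varphi)|\lesssim\delta_0^{1/20}$, uniformly over spatial translates by at most $\ell^{1+\gamma_0}$. A partition of unity gives (R2).

\step6 For (R3), we return to \eqref{Hdot} with $\Lambda$ of side $\delta_3\ell$, and compute the boundary terms. Let $\theta_1(\rho)$ be $\theta$ evaluated at the point of $[\delta_1,K-\delta_1]$ nearest to $\rho$. Then
\begin{equation}\label{clip}
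e^{\theta_1}\Psi\le\Phi+C\delta_1,\qquad e^{-\theta_1}\Phi\le\Psi+C\delta_1,\qquad e^{|\theta_1|}\lesssim\delta_1^{-1}.
\end{equation}
Write $\theta_x,\Phi_x,\Psi_x$ for the values of $\theta_1,\Phi,\Psi$ at $\uu(t,x)$. By \eqref{young}, for any function $\omega>0$ of the configuration,
\[
\xi\log X\le(X/\omega-1)+\log\omega+\delta_1|\log\omega|+\big(1+C\delta_1^{-1}|\log\omega|\big)\Ent(\xi).
\]
We choose $\omega$ according to the type of the jump $x\to y$. In all cases $|\log\omega|\lesssim\log\ell$.

\emph{Type 1: the length is at most $\delta_2\ell$, and the jump is determined by sites of $\Lambda$.} For $\mathcal L_0$, this means that $\Lambda$ contains all sites within $C_0$ of $x$. Take $\omega=1$. By Step 2, these jumps contribute at most the terms $E[\tau_x\mathsf w]$ and $p(y-x)E[g_y-g_x]$.

\emph{Type 2: longer jumps inside $\Lambda$.} Take $\omega=e^{\theta_y-\theta_x}$. Here $E[\rr X]\le p(y-x)E[g_yh_x]$. By \eqref{LE} and \eqref{clip},
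\[
E[\rr(X/\omega-1)]\le Cp(y-x)\big(\delta_1+\delta_1^{-2}(\epsilon(t,x)+\epsilon(t,y))\big).
\]

\emph{Type 3: the other jumps of length at most $r$ with an endpoint in $\Lambda$.} For an exit, take $\omega=e^{-\theta_x}$. Write $E[\rr\mid\eta_\Lambda]=g_xF$, with $F\ge0$ bounded by a constant times the maximal rate. Then $E[\rr X]\le E[h_xF(\eta^{x,+})]$, where $\eta^{x,+}$ has one more particle at $x$.

As $x$ is within $r$ of the boundary, \eqref{LE} applies with $A=\Lambda\setminus\{x\}$. If $\eta_x$ had exactly the conditional law $\nu_{\uu(t,x)}$, then by \eqref{rec} the means of $h_xF(\eta^{x,+})$ and $g_xF$ would be $\Psi_x\tilde F$ and $\Phi_x\tilde F$, for one number $0\le\tilde F\le\sup F$. So $E[\rr(X/\omega-1)]$ is at most $C(\delta_1+\epsilon/\delta_1)$ times the maximal rate.

Entrances are symmetric, with $\omega=e^{\theta_y}$. For a jump of $\mathcal L_0$ near the boundary with both endpoints in $\Lambda$, take $\omega=1$ and apply \eqref{LE} to both endpoints.

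\emph{Type 4: exits and entrances longer than $r$.} For exits from $x$, let $Y=\sum p(y-x)h_y$, summed over $y\notin\Lambda$ with $|y-x|>r$. Let $\tilde Y$ be the same sum with $\Psi_y+\delta_1$ in place of $h_y$. Take $\omega=e^{-\theta_x}\max(1,Y/\tilde Y)$. Since $\tilde Y$ is deterministic,
\[
E[g_xYX/\omega]\le\tilde Ye^{\theta_x}E[h_x],\qquad Y\log\max(1,Y/\tilde Y)\le\delta_1^{-1}(Y-\tilde Y)_+ .
\]
By (i), (ii) and \eqref{clip}, these exits contribute at most $-\theta_x\Phi_x\tilde Y$, plus an error. Entrances are symmetric.

In summary, a jump of type 2, 3 or 4 contributes at most its equilibrium rate times $\theta_y\one_{y\in\Lambda}-\theta_x\one_{x\in\Lambda}$. Apart from the cost, the error is on average $O(\delta_1\log\ell)$ per unit of maximal rate.

\step7 Apply Step 6 to the centered translates $\Lambda+y'$. Multiply by $\ell^{-n}\varphi(t,y')/|\Lambda|$, sum over $y'$, and integrate in time. In this normalization, jumps of type 2 have total rate $O(1/\delta_2)$, and those of types 3 and 4 have total rate $O(1/\delta_3)$. So the errors of Step 6, including the cost and the jumps longer than $\ell^{1+\gamma_0}$, add up to $O(\delta_2\log\ell)$. By (iii), the left side becomes $-\int S(\uu)\partial_t\varphi^\square$.

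A jump longer than $\delta_2\ell$ contributes $p(y-x)\Phi_x\Psi_y\big(\theta_y\varphi^\square(y)-\theta_x\varphi^\square(x)\big)$. Together these give $\int\varphi^\square\theta_1\mathcal N_m$, with $m=\one_{|z|>\delta_2}$ in rescaled units.

For the shorter jumps, put
\[
z_*=\sum_{|z|\le\delta_2\ell}z\,p(z),\qquad f_*=f_0+z_*\Phi\Psi,\qquad\psi_*=\tilde\psi+z_*\Phi .
\]
A jump by $z$ crosses the boundary for a proportion $O(|z|/(\delta_3\ell))$ of the cubes that it meets. So, by \eqref{modulus}, in types 3 and 4 we may evaluate $\uu$ at $x$ in place of $y$, with total error $O(\Gamma\delta_2^{1/8}/\delta_3)$. These jumps then give $\int\theta_1f_*\cdot\nabla\varphi^\square$. Summation by parts and (i) show that type 1 gives $-\int\psi_*\cdot\nabla\varphi^\square$. In both terms, replacing differences of the weights by $\nabla\varphi^\square$ costs $O(\delta_2/\delta_3)$. Thus, in rescaled units,
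\[
-\int\big[S(\uu)\partial_t\varphi^\square+(\theta_1f_*-\psi_*)(\uu)\cdot\nabla\varphi^\square\big]\le\int\varphi^\square\,\theta_1(\uu)\,\mathcal N_m+C\Gamma\delta_3 .
\]

Finally, $\theta_1(\rho)=\theta(\delta_1)+\int_{\delta_1}^{K-\delta_1}\one_{\rho>c}S''(c)\,dc$. By \eqref{onsager}, up to constants and $O(\delta_1)$, the pair $(S,\theta_1f_*-\psi_*)$ is the same superposition of $(\rho,f_*)$ and the Kru\v zkov pairs for $f_*$. Step 5 removes the multiple of $(\rho,f_*)$. We return to the nonlocal form of the short jump flux by \eqref{localflux} and \eqref{modulus}, and apply \eqref{kato} with $\chi=\one_{\uu>c}$. This gives (R3), with error $\Gamma^C\delta_3\le\delta$. \qed

\section{Nearly constant boxes: Proof of Proposition \ref{Pflat}}\label{flat}

In this section, $N=\|u-c\|+\mu$. By \eqref{triv} we may assume $N^\varpi\le\Gamma^{-1}$. Choose $c'$ with $|c'-c|\le N$ and $\dd:=\min(c',K-c')\ge N$.

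To treat densities near $0$ and $K$, we use
\[
H(a,a')=\big(\sqrt a-\sqrt{a'}\big)^2+\big(\sqrt{K-a}-\sqrt{K-a'}\big)^2 ,
\]
which is convex in each variable. Let $S_1(a|a')$ be the integral of $|a-e|S''(e)$ over the $e\in[\delta_1,K-\delta_1]$ between $a$ and $a'$. From $S''(e)\asymp1/\min(e,K-e)$, bounding logarithms by $\Gamma$, we have
\begin{gather*}
H(a,a')\lesssim S_1(a|a')+\delta_1,\qquad S_1(a|c')\lesssim\Gamma H(a,c'),\qquad|\theta_1(a)-\theta_1(c')|\lesssim\Gamma\sqrt{H(a,c')/\dd},\\
H(a,c')\lesssim|a-c'|^2/\dd,\qquad|a-a'|^2\lesssim H(a,a')\big(\dd+H(a,c')+H(a',c')\big).
\end{gather*}

\step1 We derive an energy inequality. For $3/2\le a\le5/2$, put $a^+=a+1/(2J)$ and $\mathcal H(a)=\int_{Q_a}H(u,c')$. Take a cutoff $\psi$ of the form $\varphi^\square$, equal to $1$ on $Q_a$ and supported in $Q_{a+1/(4J)}$. Use (R3) with the test function $\psi\,\overline{\one_{t\le t_1}}$. For levels below $c'$, replace $\Pi^+$ by $\Pi^-$, using (R2).

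Consider first the jumps of length at most $1/(4J)$. Their flux terms, and the local terms containing derivatives of $\psi$, are bounded by $C\int_{Q_{a^+}}S_1(u|c')$. Their part of $\mathcal D^m$, integrated over levels, is at least a constant times $\int k(x-y)S_1(u(x)|u(y))\,dx$ at the point $y$, the integral being over $\delta_2<|x-y|\le1/(4J)$.

By \eqref{kato}, the longer jumps produce the source $(\theta_1(u)-\theta_1(c'))\mathcal N$, where $\mathcal N$ is their net inflow. Decompose $\mathcal N$ at the level $c'$. The outflows have the favorable sign, and the inflows are bounded by a constant times $N(t)=\int\langle x\rangle^{-n-\alpha}|u-c'|\,dx$. With $e(t)=\int\psi H(u,c')\,dx$, we get, up to negligible terms,
\[
\sup\bar e+\mathcal S(a)\lesssim\Gamma\mathcal H(a^+)+\Gamma\dd^{-1/2}\int N(t)\sqrt{e(t)}\,dt,
\]
where
\[
\mathcal S(a)=\int_{(t,y)\in Q_a}\int_{\delta_2<|x-y|\le1/(4J)}k(x-y)S_1(u(x)|u(y)).
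\]
By (R1), we may replace $e$ by $\bar e$ on the right. Since $\int_{-3}^3N(t)\,dt\lesssim N$, we conclude that
\begin{equation}\label{cacc}
\mathcal S(a)\lesssim\Gamma^2\big(\mathcal H(a^+)+N^2/\dd\big).
\end{equation}
This step used only $\dd\ge\mu$ and $N\gtrsim\|u-c'\|+\mu$. By the lower bound on $k$, for $\mu\le\tau\le\Gamma^{-1}$,
\begin{equation}\label{small}
\int_{Q_a}\tau^{-n}\int_{|z|\le\tau}H(u(x+z),u(x))\,dz\lesssim\tau\Gamma^3\big(\mathcal H(a^+)+N^2/\dd\big).
\end{equation}

\step2 Next we bound $\mathcal H$ in terms of $N$. Let $j$ be the kernel which mollifies at scale $\tau$ in space and $\delta^{1/4}$ in time, and let $\hat u=j*u$. At fixed $x$, the time integral of $|\hat u-c'|$ is $O(\tau^{-n}N)$. By (R2), its total variation in time is $O(\tau^{-n-1}N)$. Hence $|\hat u-c'|\lesssim\tau^{-n-1}N$ on $Q_{5/2}$.

Now $H(u,c')\lesssim H(u,\hat u)+|\hat u-c'|^2/\dd$. Take $\tau=\Gamma^{-5}$. Convexity, (R1) and \eqref{small} give
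\[
\mathcal H(a)\le\Gamma^{-1}\mathcal H(a^+)+\Gamma^CN^2/\dd .
\]
After $J$ iterations, $\mathcal H(2)\le\Gamma^CN^2/\dd$.

Insert this in \eqref{small} for general $\tau$, and recall that $N^2/\dd\le N\le\dd$. The last of the inequalities for $H$ and the Cauchy--Schwarz inequality yield
\begin{equation}\label{relmod}
\int_{Q_{3/2}}\int j(w)|u(\cdot+w)-u|\,dw\le\Gamma^C\tau^{1/2}N .
\end{equation}
Also, $\int_{Q_{3/2}}v^2\le\Gamma^C(\tau N+\tau^{-2n-2}N^2)$. With $\tau=N^{4\varpi}$, this reads
\begin{equation}\label{revH}
\int_{Q_{3/2}}v^2\le\Gamma^CN^{1+4\varpi}.
\end{equation}

\step3 We now linearize the short jumps. Let $m(z)=\min(1,|z|/\sigma)^{n+\alpha}$. Then $\min(I_+,I_-)\ge G_c$ up to a negligible term, and $O_\pm\le\Gamma^Cv_\pm$. Let $T_0(z)$ be the value of $T(x,x+z)$ when $u\equiv c$, and put
\[
\mathcal A\psi=\partial_t\psi+f_0'(c)\cdot\nabla\psi+\Phi'(c)\int(1-m(z))T_0(z)\big(\psi(\cdot+z)-\psi\big)\,dz .
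\]
For $\psi$ supported in $Q_{5/4}$, both of the formulas
\[
\Pi(\psi)\approx-\int v\,\mathcal A\psi-\int\psi\,\mathcal N_m,\qquad\Pi_c^+(\psi)\approx-\int v_+\mathcal A\psi-\int\psi(I_+-O_+)
\]
hold with error at most $C\sup|\nabla_x\psi|\int_{Q_{3/2}}v^2$.

Take $\tau=N^{2\varpi}$, $\hat v=j*v$ and $\psi=j*(\varphi\one_{\hat v>0})$. The adjoint $\mathcal A^*$ is a translation invariant Markov generator, so $\mathcal A^*\hat v_+\ge\one_{\hat v>0}\mathcal A^*\hat v$. By (R2) and \eqref{revH},
\[
-\int\hat v_+\mathcal A\varphi\le-\int v\,\mathcal A\psi\le\int\psi\,\mathcal N_m+\Gamma^CN^{1+2\varpi}.
\]
By \eqref{relmod}, we may replace $\hat v_+$ by $v_+$ at cost $\Gamma^CN^{1+\varpi}$. We may replace $\psi$ by $\varphi\chi$, where $\chi=j*\one_{\hat v>0}$, at cost $\Gamma^C\tau N$.

Finally apply \eqref{kato}. Its first bracket dominates $G_c$. Its second bracket is at most
\[
\Gamma^C(v_+-\chi v)\le\Gamma^C\int j(w)|v-\hat v(\cdot+w)|\,dw,
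\]
whose integral over $Q_1$ is at most $\Gamma^CN^{1+\varpi}$ by \eqref{relmod}. \qed

\section{Renormalization: Proof of Proposition \ref{Pren}}\label{ren}

We work in units of $\ell$, with the field $u$ obtained from $u_\ell$. Fix a function in $\mathcal T_1$, and let $\phi$ be its dilation by $R$. Thus $\phi$ is supported in $Q_R$ and has Lipschitz constant $1/R$. In these units, the gain at scale $L$ is
\[
G'_c=\min(k_{\sigma'}*v_+,\,k_{\sigma'}*v_-),\qquad\sigma'=RL^{-3b}\ge\sigma .
\]
We will prove that
\begin{equation}\label{goal}
\int\Big[\Pi_c^+(\phi)+\vartheta_L\int\phi\,G'_c\Big]\m(dc)\le\mathcal E,
\end{equation}
where $\mathcal E$ stands for any bound of the form $\Gamma^CR^{n-1/8}$.

This suffices. Indeed, $u_L$ is uniformly within $CR^{\gamma_0-1}$ of the mollification of $u_\ell$ at scale $L^{1-\gamma_0}$. So, by (R1) in the $\ell$-boxes, $\|u_L-u_\ell\|\le R^{-1/2}$ in the norm of the $L$-box. After dividing \eqref{goal} by $R^n$ and using \eqref{lip}, we get \eqref{adm} at scale $L$ with error $\Gamma^CR^{-1/8}\le L^{-\beta}$.

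Errors of size $\Gamma^C\mu$ per unit volume of $Q_{2R}$ are included in $\mathcal E$. So are interactions between $Q_{2R}$ and points with $|x|>R^4$. By (R1), we may therefore replace $v_\pm$ by their time mollifications $\bar v_\pm$ in the gains and in the error terms. We do so without comment, and we often omit the index $c$.

\step1 We introduce local masses above and below the level $c$. Let $W_s$ be the probability density on $\R^n$ proportional to $\langle x/s\rangle^{-n-\alpha}$, and $w$ the probability density on $\R$ proportional to $\langle t\rangle^{-J}$. With $D=\Gamma^2$, put
\begin{gather*}
P_\pm=W_D*\bar v_\pm,\qquad P=\min(P_+,P_-),\qquad M_\pm=w*P_\pm+\mu,\\
M=M_++M_-,\qquad M_*=\min(M_+,M_-),\qquad A=\int M_*\,\m(dc).
\end{gather*}
Let $\lambda_D=\lambda D^{-\alpha}$. A \emph{cell} is the product of a unit time interval and a cube of side $D$. The following facts are immediate from the form of the weights.
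\begin{itemize}
\item[(F1)] The logarithms of $M_\pm$ and $A$ have time derivative $O(1)$ and spatial gradient $O(1/D)$.
\item[(F2)] $W_D*W_D\lesssim W_D$, $W_D*M\lesssim M$ and $w*M\lesssim M$.
\item[(F3)] The mean of $\bar v_\pm$ on a cell, and the mean of $P_\pm$ on a unit time interval, are $O(M_\pm)$ there.
\item[(F4)] $k_\sigma\gtrsim\lambda_DW_D$, so that $G\gtrsim\lambda_DP$. Also $k\lesssim\lambda_DW_D$ on $|z|\ge D$, and $\int_{|z|\le1}k_\sigma\gtrsim\Gamma^2$.
\end{itemize}

At any point, one of $v_+,v_-$ vanishes. Hence $M_*-\mu$ is at most an average of $|u(\cdot+z)-u|$ against a space-time kernel with first moment $O(D)$. By (R1) for the $L$-box,
\begin{equation}\label{comm}
\frac1R\int\m(dc)\int_{|t|\le2R}\langle x/R\rangle^{-n-\alpha}M_*\le\mathcal E .
\end{equation}
This bound will account for every term which comes from the variation of $\phi$.

\step2 Conservation of mass prevents the majority from changing quickly. We claim that there is $s_0=\Gamma^{-C}$ such that, for $|t|\le3R$ and $|x|\le2R^4$,
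\begin{itemize}
\item[(a)] $M_*\lesssim w*P+\mu$;
\item[(b)] if $M_+\le M/4$, then $P_-\ge M/3$;
\item[(c)] if $M_+\le\Gamma s_0M$, then $G=k_\sigma*\bar v_+$.
\end{itemize}
The same holds with the signs exchanged.

For $s\in\{\sigma,D\}$, we have $|\nabla W_s|+\int k(z)|W_s(\cdot+z)-W_s|\,dz\lesssim W_s/s$. So (R2) gives
\begin{equation}\label{ode}
|\partial_tW_s*\bar v|\lesssim s^{-1}W_s*(\bar v_++\bar v_-)+\mu^2 .
\end{equation}
Fix $x$ and let $X=P_+-P_-$. Then $|X'|\lesssim(|X|+P)/D+\mu^2$. By Gronwall's lemma, for $|t'-t|\le\Gamma$,
\[
|X(t')-X(t)|\lesssim\Gamma^{-1}|X(t)|+D^{-1}\Big|\int_t^{t'}P\Big|+\Gamma\mu^2 .
\]
Against $w(t'-t)$, the last two terms integrate to $O(\Gamma^{-1}(w*P+\mu))$, and the times $|t'-t|>\Gamma$ have weight $O(\mu^2)$. If $X(t)\le0$, then $X(t')_+$ is bounded by these last two terms. As $P_+=P+X_+$, this gives (a). We also get $|X-(M_+-M_-)|\lesssim M/\Gamma$, which gives (b).

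For (c), choose $B_0=\Gamma^C\ge\Gamma$ with $B_0^{-1}W_D\le W_\sigma\le\sigma B_0W_D$. On $[t,t+B_0^{-3}]$ we have $P_-\gtrsim M$, $|X|\lesssim M$ and $\int P_+\lesssim M_+$. Compare $W_\sigma*\bar v$ at time $t$ with its mean on this interval, using \eqref{ode}:
\[
W_\sigma*\bar v\le-cB_0^{-1}M+C\big(B_0^4M_++B_0^{-2}M+\mu^2\big).
\]
The right side is negative if $s_0=B_0^{-7}$.

\step3 We now define the cutoffs. Let $A_0=\ell^{-\beta/2}$ and
\[
s_\pm=\min\Big\{1,\max\Big(\frac{M_\pm}{s_0M},\frac A{A_0}\Big)\Big\},\qquad a_\pm=s_\pm^J,\qquad\zeta=a_++a_--1 .
\]
At each point at least one of $a_+,a_-$ equals $1$, and therefore
\[
\zeta=\max(Z,\zeta^\circ),\qquad Z=\min(1,A/A_0)^J,\qquad\zeta^\circ=\min\big(1,M_*/(s_0M)\big)^J .
\]
Note that $Z$ does not depend on $c$. The logarithms of all these functions satisfy the bounds in (F1). Let $U_\pm=\bar v_\pm\one_{a_\pm<1}$ be the \emph{minority masses}. On a cell which meets $\{a_\pm<1\}$, we have $M_\pm=M_*\lesssim s_0M$.

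The total gain at our disposal will be
\[
\mathcal G=\int\m(dc)\int\phi\Big[\zeta G+\sum_\pm(1-a_\pm)\,k_\sigma*(\bar v_\pm-U_\pm)\Big].
\]
It controls two quantities:
\begin{align}
\Gamma^2\int\m(dc)\int\phi\,a_\pm U_\pm&\lesssim\mathcal G+\mathcal E,\label{strong}\\
\lambda_D\int\m(dc)\int\phi\,\zeta M_*&\lesssim\mathcal G+\mathcal E.\label{weakgain}
\end{align}
For \eqref{strong}, suppose $a_+(x)<1$ and $|y-x|\le1$. Then $\zeta(y)\gtrsim a_+(x)$, and (c) applies at $y$. Now use the last part of (F4) and \eqref{comm}.

For \eqref{weakgain}, start from (a), and let $C'$ be a large constant. Consider the times $t'$ at which $M_*/M$ is less than $1/C'$ times its value at $t$. By (F1)--(F3), they contribute $O(M_*(t)/C')$ to $w*P(t)$, and this can be absorbed on the left. At the other times, $\zeta^\circ(t')\gtrsim\zeta^\circ(t)$. Hence
\[
\zeta^\circ M_*\lesssim w*(\zeta^\circ P)+\mu .
\]
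The same argument, with $A$ in place of $M_*/M$, gives $ZA\lesssim w*\big(Z\int P\,d\m\big)+\Gamma\mu$. Now \eqref{weakgain} follows from (F4) and \eqref{comm}.

\step4 Since $1=\zeta+(1-a_+)+(1-a_-)$, we have
\begin{equation}\label{split}
\Pi^+_c(\phi)=\Pi_c^+(\phi\zeta)+\sum_\pm\Pi_c^\pm\big(\phi(1-a_\pm)\big)+\Pi\big(\phi(1-a_-)\big).
\end{equation}
The last term is negligible by (R2). Put $B=\log^2\ell$. In this step we show that
\begin{equation}\label{mainterm}
\int\Big[\Pi_c^+(\phi\zeta)+\vartheta_\ell\int\phi\zeta G\Big]\m(dc)\le\mathcal G/B+\mathcal E .
\end{equation}
Write $\zeta=Z+(\zeta^\circ-Z)_+$, and use a partition of unity subordinate to the $\ell$-boxes. Let $\phi_1=\phi+R^{-1}\one_{Q_{R+3}}$. On each box, the Lipschitz constants of the two resulting test functions are bounded by a constant times the means of $\phi_1Z$ and $\phi_1\zeta^\circ$.

The first test function does not depend on $c$, so \eqref{adm} applies in admissible boxes. The inadmissible ones contribute at most $\Gamma^CR^{1/2}\le\mathcal E$, by \eqref{triv}. The error from the admissible ones is $C\ell^{-\beta}\int\phi_1Z$. Where $A\le A_0/\Gamma$, we have $Z\le\mu^5$. Elsewhere, $\ell^{-\beta}Z\le\Gamma\ell^{-\beta/2}ZA$.

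For the second test function we use Proposition \ref{Pflat}, level by level. Boxes with $\zeta^\circ\le\Gamma^{-J}$ contribute to $\mathcal E$, and boxes with $Z\equiv1$ contribute nothing. In the remaining boxes, $A\lesssim A_0$ and
\[
\|u-c\|+\mu\le\Gamma^CM\le\Gamma^CM_* .
\]
The function $c\mapsto M_*$ is $1$-Lipschitz. So thickness gives $M_*^2\le4\Gamma A$ for $c\in\operatorname{supp}\m$. The error in such a box is thus at most $\Gamma^C\ell^{-\beta\varpi/4}\phi_1\zeta^\circ M_*$.

Altogether, the left side of \eqref{mainterm} is at most
\[
\Gamma^C\ell^{-\beta\varpi/4}\int\m(dc)\int\phi_1\zeta M_*+\mathcal E .
\]
As $b\ll\beta$, the claim follows from \eqref{weakgain} and \eqref{comm}.

\step5 We turn to the middle terms in \eqref{split}, and claim that
\begin{equation}\label{minor}
\int\Big[\Pi_c^\pm\big(\phi(1-a_\pm)\big)+\int\phi(1-a_\pm)\,k_\sigma*(\bar v_\pm-U_\pm)\Big]\m(dc)\le C\mathcal G/B+\mathcal E .
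\end{equation}
Take the sign $+$; the other is symmetric. The increment of $\phi(1-a_+)$ from $x$ to $y$ is
\[
\phi(y)\big(a_+(x)-a_+(y)\big)+(1-a_+(x))\big(\phi(y)-\phi(x)\big),
\]
and $\int k(y-x)|\phi(y)-\phi(x)|\,dy\lesssim R^{-1}\langle x/R\rangle^{-n-\alpha}$. Hence, up to terms covered by \eqref{comm},
\[
\Pi_c^+\big(\phi(1-a_+)\big)\le C\int\phi\,a_+U_++\iiint T(x,y)V_+(x)\,\phi(y)\big(a_+(y)-a_+(x)\big).
\]
The first term is controlled by \eqref{strong}. In the triple integral, the points $x$ with $a_+(x)=1$ contribute at most $-\int\phi(1-a_+)k_\sigma*(\bar v_+-U_+)$. It remains to bound
\[
\int\m(dc)\iiint k(y-x)\,U_+(x)\,\phi(y)\big(a_+(y)-a_+(x)\big)_+ .
\]
We divide the pairs $(x,y)$ into three classes.

\emph{Pairs with $s_+(y)\le Bs_+(x)$.} Here $(a_+(y)-a_+(x))_+\lesssim B^Ja_+(x)\min(1,|x-y|)$. By \eqref{strong}, the contribution is at most $CB^J\Gamma^{-2}\mathcal G+\mathcal E$. By (F1), this class contains all pairs with $|x-y|\le D$. For the other pairs we may therefore use $k\lesssim\lambda_DW_D$, and average over cells by (F3).

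\emph{Other pairs with $a_+(y)=Z(y)$.} Here $A(x)\le A(y)/B$. The cell mean of $\int U_+\,d\m$ at $x$ is $O(A(x))$. So the contribution is at most $C\lambda_DB^{-1}\int\phi_1ZA$, and \eqref{weakgain} applies.

\emph{The remaining pairs.} Here $s_+(y)=s^\circ(y)$, where $s^\circ=\min(1,M_+/(s_0M))$, and $M_+(x)\le s_0s^\circ(y)M(x)/B$. With $\Omega=\{M_+\le Cs_0M\}$, the contribution is at most
\begin{equation}\label{third}
\frac{C\lambda_D}B\int\m(dc)\int\phi_1\,s_0(s^\circ)^{J+1}\,W_D*(M\one_\Omega).
\end{equation}
Where $M_-\ge s_0M$, we have $(s^\circ)^J=\zeta^\circ$ and $s_0s^\circ M\le M_*$. This part of \eqref{third} is controlled by (F2) and \eqref{weakgain}.

For the other part, note that on $\Omega$ the unit time mean of $P_-$ is at least $cM$, by (b). The unit time mean of $W_D*U_-$ is $O(s_0M)$. So $M\one_\Omega$ is bounded by a constant times the unit time mean of $W_D*(\bar v_--U_-)$. By (F1) and (F2), this part of \eqref{third} is at most
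\[
\frac{C\lambda_D}B\int\m(dc)\int\phi\,\one_{M_-\le Cs_0M}\,W_D*(\bar v_--U_-)+\mathcal E .
\]
On the set in the indicator, $1=(1-a_-)+\zeta$ and $M_-=M_*$. By (F4), the term with $1-a_-$ is at most $C\mathcal G/B$. In the term with $\zeta$, bound the convolution by $P_-$, and use (F3) and \eqref{weakgain}. This proves \eqref{minor}.

\step6 Combining \eqref{split}, \eqref{mainterm} and \eqref{minor}, we get
\[
\int\Pi_c^+(\phi)\,\m(dc)\le-(\vartheta_\ell-C/B)\,\mathcal G+\mathcal E\le-\vartheta_L\mathcal G+\mathcal E,
\]
because $\vartheta_\ell-\vartheta_L\asymp1/\log\ell$.

Finally, $k_{\sigma'}\le k_\sigma$. So the bracket in the definition of $\mathcal G$ is at least $G'-k_{\sigma'}*(U_++U_-)$. Since $k_{\sigma'}*\phi\le\Gamma^CR^{-1}\langle x/R\rangle^{-n-\alpha}$, the bound \eqref{comm} gives $\mathcal G\ge\int\m(dc)\int\phi G'-\mathcal E$. This proves \eqref{goal}. \qed

\section{The initial scale: Proof of Proposition \ref{Pbase}}\label{base}

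A unit atom is $\ell_0^b$-thick once $\ell_0^b\ge K$. The measures in (a) have mass $O(\log\ell_0)$. They give mass at least $cs$ to the $s$-neighborhood of any point of their support, because $S''$ is bounded below and only four cells were removed. So they are also $\ell_0^b$-thick.

\subsection{Entropies near $S$}
In (R3), $\mathcal D_c^m\ge G_c$ up to a negligible term. Averaging a test function over translations amounts to translating $u$. So, by (R1) and \eqref{lip}, we may replace $\varphi^\square$ by $\varphi$. Thus \eqref{adm} holds for the measure $S''\one_{[\delta_1,K-\delta_1]}dc$, with a negligible right side.

By \eqref{triv} and (R2), the integrand in \eqref{adm} is at most $\Gamma^C\min(c,K-c)+C\delta$ in absolute value. Removing four cells and adding an atom of mass $\varepsilon_0$ therefore changes the integral by at most $\Gamma^C(\varepsilon_0+\delta)$. Since $\varepsilon_0\lesssim\ell^{-3\beta}$, part (a) follows.

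\subsection{Small drift}
Here $\varepsilon_1\le\delta$. Let $\mathcal K\psi=\int k_s(z)(\psi(\cdot+z)-\psi)\,dz$. For $\varphi\in\mathcal T_3$,
\[
\Pi_c^+(\varphi)=-\int(v_+\partial_t\varphi+V_+\mathcal K\varphi)+O(\delta).
\]
Let $\hat u$ and $\hat\Phi$ be the space-time mollifications of $u$ and $\Phi(u)$ at scale $\delta^{1/(2n+4)}$. By (R2), $\partial_t\hat u=\mathcal K\hat\Phi+O(\delta^{1/2})$ on $Q_{5/2}$. By (R1), $\hat u-u$ and $\hat\Phi-\Phi(\hat u)$ are negligible in norm. Moreover,
\[
\int_{Q_2}\int k_s(z)|\hat\Phi(\cdot+z)-\hat\Phi|^2\,dz\le\Gamma^C .
\]
For $\delta_2<|z|\le1/(4J)$, this follows from \eqref{cacc} with $c'=K/2$ and Jensen's inequality. For smaller $z$ use the Lipschitz bound on $\hat\Phi$, and for larger $z$ its boundedness.

We first improve the regularity in time. For $0<\tau\le\mu$, let $\Delta F(t)=F(t)-F(t-\tau)$ and $U(t)=\tau^{-1}\int_{t-\tau}^t\hat\Phi$. Then $\Delta\hat\Phi=\tau\partial_tU$ and $\Delta\hat u=\tau\mathcal KU+O(\delta^{1/2})$. Let $\psi$ be a smooth cutoff, equal to $1$ on $Q_{5/4}$ and supported in $Q_{3/2}$. As $\Phi'$ is bounded below, up to negligible terms,
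\begin{align*}
\int\psi|\Delta\hat u|^2\lesssim\tau^2\int\psi\,\partial_tU\,\mathcal KU
&=\frac{\tau^2}4\iiint k_s(y-x)\,\partial_t\psi(y)\big(U(y)-U(x)\big)^2\\
&\quad-\frac{\tau}2\iiint k_s(y-x)\,\Delta\hat\Phi(x)\big(\psi(y)-\psi(x)\big)\big(U(y)-U(x)\big).
\end{align*}
The first term is at most $\Gamma^C\tau^2$. By (R1), the second is $O(\Gamma\tau^{9/8}+\delta)$.

Now fix $\tau=\mu$ and put $\tilde u=\Phi^{-1}(U)$. The last estimate, used for all lags up to $\tau$, gives
\[
\int_{Q_1}\big(|\Delta\hat u|^2+|\hat u-\tilde u|^2\big)\le\Gamma^C\tau^{9/8}.
\]
Let $E=\int(\cdot-e)_+E''(e)\,de$, where $E''\lesssim\tau^{-1/16}$ is a probability density on $[0,K]$ supported within $\tau^{1/16}$ of $c$. By convexity,
\[
\Delta E(\hat u)\le E'(\tilde u)\,\Delta\hat u+C\tau^{-1/16}|\hat u-\tilde u|\,|\Delta\hat u| .
\]
Multiply by $\varphi/\tau$, with $\varphi\in\mathcal T_1$, and integrate. Using (R1) on the left,
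\[
-\int E(u)\,\partial_t\varphi\le\int\varphi\,E'(\tilde u)\,\mathcal K\Phi(\tilde u)+\Gamma^C\tau^{1/16}.
\]
Apply \eqref{kato} to the field $\tilde u$ and the kernel $k_s$, with $m=1$ and $\chi=\one_{\tilde u>e}$, and integrate against $E''(e)\,de$. Then return from $(\tilde u,e)$ to $(u,c)$ by (R1) and \eqref{lip}. The result is
\[
\Pi_c^+(\varphi)+\int\varphi G_c\le\Gamma^C\mu^{1/16}\le\ell^{-\beta},
\]
which proves part (b). \qed

\end{document}
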